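\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\swapnumbers
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\para}[1]{\par\medskip\refstepcounter{lemma}\noindent\textbf{\thelemma\ #1.}\ }
\newenvironment{satz}[1]{\par\medskip\noindent\textbf{Theorem #1.}\ \itshape}{\par\medskip}
\newcommand{\TT}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathscr C}
\newcommand{\DD}{\mathscr D}
\newcommand{\EE}{\mathscr E}
\newcommand{\MM}{\mathscr M}
\newcommand{\NN}{\mathscr N}
\newcommand{\ZZ}{\mathscr Z}
\newcommand{\Sp}{\mathscr S}
\newcommand{\PP}{\mathbf P}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\den}[1]{[\![#1]\!]}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Enc}{Enc}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\id}{id}
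\DeclareMathOperator{\colim}{colim}

\title{A dichotomy for infinite coherence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Call a homotopy coherent structure definable if a closed type of homotopy type theory denotes its classifier in every presheaf $\infty$-topos. We show that definability is governed by Taylor terms. Theorem~A: a space with nilpotent components is the homotopy fixed point space of its join with a certain fixed $\Gamma$-space. Theorem~B: coherent diagrams of spaces with this fixed point property are definable, for every recursively presented shape. Theorem~C: an automorphism of an $\infty$-topos can fix all diagrams up to a given dimension and still move a cube. Theorem~D: each closed type is blind to such automorphisms once that dimension is large. Together these give the dichotomy (Theorem~E): if a recursively presented equational theory has a Taylor term, then the coherent algebras of all its recursively presented extensions are definable, and if it has none, then finitely many extra unary operations make it undefinable.
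\end{abstract}

\section*{Introduction}

Joyal and Kock~\cite{JK} showed that a weak unit in a monoidal $2$-category needs no coherence axioms. An object $I$, an equivalence $II\to I$, and the cancellability of $I$ produce all the higher cells. Their definition mentions nothing but equivalences, and Kraus~\cite{Kraus} has since used one of the same form for the identities of an $\infty$-category. Behind this lies a general question. A homotopy coherent structure consists of infinitely many cells. When can it be specified by a finite text, in a language which knows about spaces and equivalences but has no strict equality?

Homotopy type theory~\cite{HoTT} is a generous language of this kind, since it has recursion, universes and homotopy colimits. There the question is known as the coherence problem. Its standard instance, raised by Voevodsky and others in 2012--13, is to define semi-simplicial types.

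\bigskip

We determine which algebraic operations have the power to make coherence definable, for themselves and for any further operations and identities imposed alongside them. They are exactly the Taylor operations of universal algebra. Groups, rings, Lie algebras, quasigroups and lattices have such an operation, so the coherent versions of all these structures are definable. A theory without one always has an undefinable extension. The same line separates the tractable constraint satisfaction problems from the NP-complete ones~\cite{Bulatov,Zhuk}.

The reason lies in the fundamental group. Among nilpotent spaces a map can be traded for a group action, and group actions are coherent for free, being families over a classifying space. In particular the coherence problem has a positive solution for semi-simplicial types with nilpotent components. Perfect fundamental groups, on the other hand, can hide a coherence cell from every diagram of lower dimension. A Taylor operation is what rules such groups out.

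\bigskip

Section~\ref{sec:taylor} recalls what we need about Taylor terms, and Section~\ref{sec:main} contains the definitions and the statements. The positive half occupies the next two sections: Section~\ref{sec:fixed} proves a fixed point theorem, and Section~\ref{sec:cubes} uses it to encode cubes of any dimension. For the negative half, Section~\ref{sec:auto} constructs the automorphisms, and Section~\ref{sec:models} shows by an ultraproduct argument that closed types cannot see them. Section~\ref{sec:dich} puts the halves together.

Two limits should be stated. The positive half is semantic: our types are shown to be correct in all presheaf $\infty$-toposes, and nothing is claimed for other $\infty$-toposes. Also, the dichotomy concerns a theory together with its extensions. An individual theory without a Taylor term, such as that of magmas, may well be definable.

\bigskip

The closest earlier positive results treat particular structures, such as higher groups, through their deloopings~\cite{BDR}, and coherent idempotents~\cite{Sh-idem}. From the latter we take the device of splitting an idempotent by a sequential limit. General solutions have so far enlarged the type theory, by a strict equality~\cite{ACKS}, by a display operation~\cite{KS}, or by an axiom~\cite{Cayley}. Our use of acyclic groups goes back to Kan and Thurston~\cite{KT}. Theorem~A is modelled on the Sullivan conjecture~\cite{Miller} and on Hopkins' resolution of a space by its joins with finite sets~\cite{Hopkins}. The model of correspondences in Section~\ref{sec:models} adapts the gluing of \cite{Sh-inv} and the spans of \cite{KL}; see \cite{Internal} for related work on internal languages. Ultraproducts of $\infty$-categories were used for a different purpose in \cite{BSS}.

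\section{Taylor terms and fundamental groups}\label{sec:taylor}

The contents of this section are due to Taylor~\cite{Taylor}.

\para{Theories} A \emph{theory} $\TT$ is an ordinary single-sorted equational theory, identified with its Lawvere category. It is \emph{recursively presented} if its operations and identities are listed by primitive recursive functions, and likewise for a category. A \emph{$\TT$-algebra} in an $\infty$-category is a functor from $\TT$ preserving finite products. Thus the identities hold up to fully coherent homotopy.

\para{Taylor terms}\label{taylor} A term $t$ is \emph{idempotent} if $t(x,\dots,x)=x$. It is a \emph{Taylor term} if moreover, for each argument position $i$, it satisfies an identity
\[
t(u_1,\dots,u_m)=t(v_1,\dots,v_m),\qquad u_j,v_j\in\{x,y\},\quad u_i=x,\ v_i=y .
\]
Examples are $xy^{-1}z$ in groups and $x\wedge y$ in semilattices. Monoids have none. The idempotent terms form a subtheory $\TT_0$. Taylor's theorem says that $\TT$ has no Taylor term if and only if there is a morphism from $\TT_0$ to the theory of sets, that is, a way of interpreting every idempotent term as a projection compatibly with substitution.

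\begin{lemma}\label{simple}
If $\TT$ has a Taylor term, then each component of a $\TT$-algebra in spaces is a simple space, hence nilpotent.
\end{lemma}

\begin{proof}
The free $\TT_0$-algebra on one generator is a point, so any base point makes the space a $\TT_0$-algebra in pointed spaces. Hence $t$ acts by homomorphisms on the groups $\pi_1$ and $\pi_k\rtimes\pi_1$. We show that such a group is abelian. Write $t(g_1,\dots,g_m)=\prod t_j(g_j)$, where the $t_j$ are endomorphisms whose images commute with one another. Setting $y=1$ in the $i$th identity gives $\prod_{j\in A}t_j=\prod_{j\in B}t_j$ with $i\in A\setminus B$. The image of $t_i$ commutes with that of the right-hand side, hence with itself. By idempotence these images generate the group.
\end{proof}

\section{Definable structures: definitions and main results}\label{sec:main}

We write $\Sp$ for the $\infty$-category of spaces. Limits, colimits and fibres are homotopy invariant, except in the strict constructions of Section~\ref{sec:models}. We assume a proper class of inaccessible cardinals, in order to interpret universes.

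\para{The type theory} We use Martin-L\"of type theory with cumulative univalent universes $U_0:U_1:\cdots$, with $\Pi$, $\Sigma$, $1$, identity types and function extensionality. Call this the \emph{core}. In addition there are the \emph{inductive types} $0$, $+$, $\N$, $W$ and pushouts, with judgemental computation rules on point constructors.

A \emph{presheaf topos} is an $\infty$-category $\EE=\Fun(\CC,\Sp)$ with $\CC$ a small $\infty$-category. It has \emph{standard interpretations} $\den{-}$ of the type theory (\ref{standard} and \ref{inductive}), in which the universes are object classifiers and the type formers have their $\infty$-categorical meaning. An object of a slice of $\EE$ is \emph{small} if it is classified by $U_0$.

\para{Definability} A theory $\TT$ is \emph{definable} if there is a closed type $A$ such that, in every standard interpretation in a presheaf topos $\EE$, the object $\den A$ represents the functor sending $\Delta$ to the space of small $\TT$-algebras in $\EE_{/\Delta}$. We use the word in the same way for other structures.

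\para{Complete spaces} Let $H$ be the presentation complex of Higman's group~\cite{Higman}. It is a finite complex which is acyclic and aspherical~\cite{DV}, and its fundamental group is infinite. Put
\[
K=\colim_k H^k,\qquad G=\pi_1K,\qquad \Gamma=G^3,\qquad Q=G*G*G .
\]
Here $*$ is the join, and $\Gamma$ acts on $Q$ factorwise. The group $G$ is torsion-free, the space $B\Gamma=K^3$ is acyclic, and $X*Q$ is simply connected for every $X$. Put
\[
RX=(X*Q)^{h\Gamma},
\]
and call $X$ \emph{complete} if the canonical map $\eta:X\to RX$ is an equivalence. A presheaf is complete if its values are. This applies also in slices, since these are again presheaf toposes.

\begin{satz}{A (Fixed points)}
Every space whose components are nilpotent is complete.
\end{satz}

\begin{satz}{B (Definability)}
For every recursively presented category $C$, the coherent $C$-diagrams of complete objects are definable.
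\end{satz}

\para{Automorphisms and monodromy} Let $\alpha$ be an automorphism of a presheaf topos $\EE$, induced by an automorphism of $\CC$. It is \emph{$k$-trivial} if $\alpha\circ x\simeq x$ for every diagram $x:J\to\EE$ indexed by a simplicial set of dimension at most $k$.

The pairs $(x,\xi)$ with $\xi:\alpha x\simeq x$ form a presheaf topos $\EE^\alpha$, on the mapping torus of $\CC$. The \emph{monodromy} of $(x,\xi)$ is the permutation $a\mapsto\xi\circ\alpha a$ of $\pi_0\Map(1,x)$.

\begin{satz}{C}
For each $n\ge2$ there are a presheaf topos $\EE$, an $(n-2)$-trivial automorphism $\alpha$, and a cube $(D_\sigma)$ of small objects, contravariant in $\sigma\subseteq\{0,\dots,n\}$, such that $\alpha D\not\simeq D$. Moreover $D_\emptyset=1$, and each presheaf $D_\sigma$ has connected colimit.
\end{satz}

\begin{satz}{D}
For each closed type $A$ there is a number $k$ such that, whenever $\alpha$ is $k$-trivial, the object $\den A$ of $\EE^\alpha$ has trivial monodromy.
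\end{satz}

\begin{satz}{E (Dichotomy)}
Let $\TT$ be a recursively presented theory.
\begin{enumerate}
\item[(i)] If $\TT$ has a Taylor term, then $\TT$ and all its recursively presented extensions are definable.
\item[(ii)] Otherwise $\TT$ has a recursively presented extension by finitely many unary operations which is not definable. The extension is finitely presented if $\TT$ is.
\end{enumerate}
\end{satz}

\section{Joins and homotopy fixed points (Theorem A)}\label{sec:fixed}

We first treat connected spaces, and then show that $R$ preserves sums.

\para{Thin spectra} Call a spectrum with $\Gamma$-action \emph{induced} if it is induced from the kernel of one of the three projections $\Gamma\to G$, and \emph{thin} if it has a finite filtration with induced quotients. Thin spectra are closed under shifts, under cofibres, and under smashing with any $\Gamma$-spectrum. A map $f$ of $\Gamma$-spaces is a \emph{local equivalence} if $\Sigma^\infty_+f$ has thin cofibre. These maps satisfy two-out-of-three and are closed under binary products. The cells of $Q$ show that $\Sigma^\infty_+Q$ is thin, so $X\to X*Q$ is always a local equivalence.

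\begin{lemma}\label{thin}
If $M$ is thin then $M^{h\Gamma}=0$.
\end{lemma}

\begin{proof}
It is enough to show $(G_+\wedge E)^{hG}=0$ for every spectrum $E$. This is the limit of the tower of spectra $M_k=(G_+\wedge E)^{h\pi_1H^k}$. Choose an element $g\ne1$ in the next factor $\pi_1H$. Since $H^k$ is finite, fixed points commute with sums, so $M_k\simeq\bigoplus_\Z E'$ with $g$ acting by the shift. Thus $1-g$ is split injective. The map $M_{k+1}\to M_k$ factors through the fibre of $1-g$, so it is null.
\end{proof}

\begin{lemma}\label{local}
A pointed local equivalence $Z\to Z'$ between connected nilpotent $\Gamma$-spaces induces an equivalence on homotopy fixed points.
\end{lemma}

\begin{proof}
The Goodwillie tower of the identity is a natural tower of principal fibrations, whose layers are the infinite loop spaces of the spectra
\[
\mathbf D_r(Z)=(\partial_r\wedge(\Sigma^\infty Z)^{\wedge r})_{h\Sigma_r}
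\]
(see \cite{Goodwillie}). It converges on connected nilpotent spaces~\cite{AK}. By Lemma~\ref{thin} it suffices to show that $\mathbf D_r(Z)\to\mathbf D_r(Z')$ has thin cofibre.

The map $\Sigma^\infty Z\to\Sigma^\infty Z'$ is a finite composite of maps $M\to M'$ with induced cofibre $N=G_+\wedge E$. For each of these, the cofibre on $\mathbf D_r$ has a finite filtration with quotients
\[
(\partial_r\wedge M^{\wedge(r-j)}\wedge N^{\wedge j})_{h(\Sigma_{r-j}\times\Sigma_j)},\qquad 1\le j\le r .
\]
Now $N^{\wedge j}$ is a sum indexed by $G^j$. Being torsion-free, $G$ acts freely on $G^j/\Sigma_j$, so there is a $\Sigma_j$-invariant $G$-map $G^j\to G$. Grouping the summands by this map shows that the quotient is induced.
\end{proof}

\begin{lemma}\label{R}
\textup{(i)} Connected nilpotent spaces are complete.
\textup{(ii)} $R$ preserves finite products of non-empty spaces.
\textup{(iii)} If $(\Gamma',Q')$ is a second copy of $(\Gamma,Q)$, then $RX\to R(X*Q')^{h\Gamma'}$ is an equivalence for every $X$.
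\end{lemma}

\begin{proof}
For (i), apply Lemma~\ref{local} to $X\to X*Q$, noting that $\Map(B\Gamma,X)\simeq X$ because $B\Gamma$ is acyclic. For (ii), apply it to $(X\times Y)*Q\to(X*Q)\times(Y*Q)$; both sides receive local equivalences from $X\times Y$. For (iii), take the $\Gamma'$-fixed points first, and apply (i) to $X*Q$.
\end{proof}

\para{The component of a fixed point}\label{component} Let $C_*$ denote integral chains. By Lemma~\ref{thin} and acyclicity, $C_*(X)\simeq C_*(X*Q)^{h\Gamma}$. This gives a natural map
\[
\lambda:RX\to\Omega^\infty C_*(X)
\]
such that $\lambda\eta$ is the Hurewicz map. For $s\in RX$, the class $c=[\lambda s]\in\Z[\pi_0X]$ has augmentation $1$. Applying the same identification to the local equivalence $X^2\to(X*Q)^2$ and to the fixed point $(s,s)$, we see that the diagonal of $c$ is $c\otimes c$. Hence $c$ is a basis element, and we say that $s$ \emph{lies over} that component of $X$. In particular $R\emptyset=\emptyset$.

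\begin{lemma}\label{two}
The set $2=\{0,1\}$ is complete.
\end{lemma}

\begin{proof}
By Lemma~\ref{R}(ii), the meet of $2$ makes $R2$ a semilattice up to homotopy, with unit $1$. Let $s\in R2$ lie over $1$. For pointed $X$, define $m:2\times X\to X$ by $m(1,x)=x$ and $m(0,x)=*$, and put $\mu=(Rm)(s,-)$. This is a self-map of $RX$, natural in $X$.

We have $\mu\eta(x)=R(m(-,x))(s)$, so naturality of $\lambda$ gives $\lambda\mu\eta\simeq\lambda\eta$. Hence $\mu$ has degree one on $RS^k\simeq S^k$ for $k\ge2$. By naturality it is an equivalence for every simply connected $X$, and by Lemma~\ref{R}(iii) for every pointed $X$. For $X=2$, pointed at $0$, we have $\mu=s\wedge-$. Since $s\wedge s=s\wedge1$ in $\pi_0R2$, it follows that $s=1$ there.

The component of $1$ is a connected $H$-space whose squaring map is homotopic to the identity, so its homotopy groups vanish. The part over $0$ is treated symmetrically.
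\end{proof}

\begin{proof}[Proof of Theorem A]
Let $i:X_0\to X$ be a component, and let $R_0\subseteq RX$ be the part lying over it. By \ref{R}(i) and \ref{component} it suffices to show that $Ri:RX_0\to R_0$ is an equivalence. Let $r:X\to X_0$ be a retraction, and $\chi:X\to2$ the characteristic function of $X_0$. Then
\[
\id_X=\gamma\circ(\chi,ir,\id_X),\qquad\text{where } \gamma(1,x,y)=x,\quad\gamma(0,x,y)=y .
\]
Apply $R$ and use \ref{R}(ii). By Lemma~\ref{two}, $R\chi$ is constant at $1$ on $R_0$, so $R(ir)$ is homotopic to the identity there. Thus $Rr$ is inverse to $Ri$.
\end{proof}

\section{Cubes as group actions (Theorem B)}\label{sec:cubes}

We exhibit $n$-cubes of complete spaces as a retract of $\Gamma^{n+1}$-spaces. The point is that the corresponding idempotent can be computed one coordinate at a time, without ever writing down a cube.

\para{Arrows} Put $\Theta X=X*Q$. To an arrow $A\to B$ associate the $\Gamma$-space
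\[
\Phi(A\to B)=A\amalg_{A\times Q}(B\times Q).
\]
It is a colimit over the weakly contractible category $Q^\triangleleft$. It maps to $B$ with fibres $F*Q$, where $F$ runs through the fibres of $A\to B$. Conversely, to a $\Gamma$-space $Y$ associate the arrow
\[
\Psi Y=\big(A\to A\amalg_{A\times B\Gamma}Y_{h\Gamma}\big),\qquad A=Y^{h\Gamma}.
\]

\begin{lemma}\label{arrow}
On arrows between simply connected spaces, $\Phi$ has simply connected values, and $\Psi\Phi\simeq\id$.
\end{lemma}

\begin{proof}
The first claim holds because $B$ and $F*Q$ are simply connected. Put $Y=\Phi(A\to B)$. We have natural maps $A\to Y\to B$. The map $Y^{h\Gamma}\to B^{h\Gamma}\simeq B$ has fibres $RF$, and $F$ is connected and nilpotent. So $A\simeq Y^{h\Gamma}$. The target of $\Psi Y$ then maps to $B$ with fibres $F*Q_{h\Gamma}$. The space $Q_{h\Gamma}$ is a colimit of powers of $K$ over a contractible poset, hence acyclic. So these fibres are acyclic and simply connected.
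\end{proof}

\para{Cubes} Define a functor $\Enc_n$ from $n$-cubes of spaces to $\Gamma^{n+1}$-spaces, a functor $\Dec_n$ in the other direction, and an endofunctor $E_n$ of $\Gamma^{n+1}$-spaces, by
\begin{align*}
\Enc_0&=\Theta, & \Enc_n&=\Phi\Enc_{n-1},\\
\Dec_0Y&=Y^{h\Gamma}, & \Dec_n&=\Dec_{n-1}\Psi,\\
E_0Y&=(Y*Q')^{h\Gamma}, & E_n&=E_{n-1}\Phi\Psi .
\end{align*}
Here an $n$-cube is an arrow of $(n-1)$-cubes, the functors $\Phi$ and $\Psi$ refer to the last factor of $\Gamma^{n+1}$, and $E_0Y$ carries the action of the second copy $\Gamma'$. By Lemma~\ref{arrow}, $\Dec_n\Enc_n\simeq\id$ on cubes of complete spaces.

\begin{lemma}\label{fix}
$E_n\Enc_n\simeq\Enc_n$ as functors on all $n$-cubes of spaces.
\end{lemma}

\begin{proof}
The functor $\Theta$ preserves weakly contractible colimits, so $\Theta$ and the $n$ copies of $\Phi$ commute with one another. Moving one copy of $\Phi$ to the outside, we see from Lemma~\ref{arrow} that the corresponding $\Phi\Psi$ fixes $\Enc_n$. Moving $\Theta$ to the outside, we see that $E_0$ does too, since $E_0\Theta X=R(X*Q')\simeq X*Q'$.
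\end{proof}

\para{Good objects} A $\Gamma$-space $Y$ is \emph{good} if $Y^{h\Gamma}$ is complete and the canonical map $Y^{h\Gamma}*Q'\to E_0Y$ is an equivalence. For $n\ge1$, a $\Gamma^{n+1}$-space $Y$ is \emph{good} if both ends of the arrow $\Psi Y$ are good, and the colimit comparison
\begin{equation}\label{comparison}
\Phi E_{n-1}\Psi Y\longrightarrow E_{n-1}\Phi\Psi Y
\end{equation}
is an equivalence.

\begin{prop}\label{good}
On good objects, $\Dec_n$ gives cubes of complete spaces, and $E_n\simeq\Enc_n\Dec_n$. If $X$ is a cube of complete spaces, then $\Enc_nX$ is good.
\end{prop}

\begin{proof}
The first sentence follows by induction from the definition. For the second, the case $n=0$ holds because $X$ and $X*Q'$ are complete. For $n\ge1$ write $X=(X_0\to X_1)$. Then $\Psi\Enc_nX$ is the arrow $\Enc_{n-1}X_0\to\Enc_{n-1}X_1$, whose ends are good by induction. The colimit cocone defining $\Phi$ of this arrow is the image under $\Enc_{n-1}$ of the cocone defining $\Phi(X_0\to X_1)$. By Lemma~\ref{fix}, $E_{n-1}$ carries it to an equivalent cocone. Hence \eqref{comparison} is an equivalence.
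\end{proof}

Let $\square$ be the poset of finite subsets of $\N$.

\begin{prop}\label{infinite}
The $\square$-diagrams of complete objects are definable. Their vertices and edges are given by terms, uniformly in the position.
\end{prop}

\begin{proof}
The space $B\Gamma$ is built from pushouts and a sequential colimit, and $Q$ is the family over it given by the join of three path types. A $\Gamma^{n+1}$-object is a family $B\Gamma^{n+1}\to U_0$. The operations $\Phi$, $\Psi$ and $E_0$ are fixed composites of pushouts, and of sums and products over constant types. So they are given by terms, as are their actions on maps and on commutative triangles. In a presheaf topos they are computed pointwise.

Operations on objects, maps and triangles can be composed, and applied in families, without further data. Recursion on $n$ therefore gives a term for $E_n$ together with its action on maps and triangles. This is all that is needed to write down \eqref{comparison}, so a second recursion gives a proposition $\mathsf{good}_n(Y)$ expressing that $Y$ is pointwise good. Let $\partial Y$ be the source of $\Psi Y$, and form the closed type
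\[
\sum_{Y:\prod_n(B\Gamma^{n+1}\to U_0)}\ \prod_{n:\N}\ \mathsf{good}_n(Y_n)\times\big(E_n\partial Y_{n+1}=Y_n\big).
\]
It denotes the limit of the tower of classifiers of good objects. By Proposition~\ref{good}, the transition map is $\Dec_{n+1}$, followed by restriction to the source face, followed by $\Enc_n$. Since $\Dec_n\Enc_n\simeq\id$, this tower is interleaved with the tower of classifiers of complete $n$-cubes. The limit of the latter classifies $\square$-diagrams.

A vertex of $\Dec_nY_n$ is obtained by repeatedly selecting an end of $\Psi$. For an edge one keeps the arrow at one step, and applies the remaining operations to it.
\end{proof}

It remains to pass from $\square$ to other shapes, by a variant of double subdivision.

\begin{lemma}\label{poset}
For a recursively presented category $C$ there are a primitive recursive poset $P$ and a functor $\pi:P\to C$ which is an $\infty$-categorical localisation at the arrows lying over identities.
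\end{lemma}

\begin{proof}
An element of $P$ consists of a finite non-empty set of indices $i\in\N$, an object $c_i$ for each index, a word $w_{ij}:c_i\to c_j$ for $i<j$, and a derivation of $w_{jk}w_{ij}=w_{ik}$ for $i<j<k$. The order is by restriction, and $\pi$ takes the last object.

We claim that the fibre $P_d$ is weakly contractible and cofinal in $\pi/d$. Choose a word for each arrow of $C$ and a derivation for each true equation. For $p\in P$, an arrow $u:\pi p\to d$, and $N$ larger than all indices of $p$, these choices determine an element $p+_uN$ with new last object $d$. Now consider the $p'\ge p$ in $P_d$ for which $p\le p'$ lies over $u$. On those with indices below $N$, the inequalities
\[
p'\ \le\ p'+_{\id}N\ \ge\ p+_uN
\]
give a null-homotopy. This proves cofinality, and the same argument with $p$ empty proves contractibility. Left Kan extension along $\pi$ is therefore given by colimits over the fibres. Its counit is invertible, and its unit is invertible exactly on the diagrams which invert the arrows in the fibres.
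\end{proof}

\begin{proof}[Proof of Theorem B]
Code $P$ as a subset of $\N$, and let $P'\subset\square$ consist of its non-empty finite chains. The map $\max:P'\to P$ is again a localisation at its fibres: each fibre has a least element, and is cofinal in the corresponding slice. A diagram on $P'$ extends uniquely to $\square$ with the initial object at $\emptyset$ and the terminal object at every non-chain, and both these objects are complete.

So the complete $C$-diagrams are the complete $\square$-diagrams for which certain vertices are empty, certain vertices are contractible, and certain composites of edges are invertible. These conditions are recursively enumerated, and cut out a subtype of the type of Proposition~\ref{infinite}.
\end{proof}

\para{Remark}\label{maps} The map assigned to a word of $C$ is a computable zigzag of edges, whose backward parts are invertible. So it too is given by a term, and further conditions can be imposed on such maps.

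\section{Automorphisms invisible in low dimensions (Theorem C)}\label{sec:auto}

\para{Construction} Fix $n\ge2$ and put $[n]=\{0,\dots,n\}$. In this section $P$ is the poset of non-empty proper subsets of $[n]$, so that $|P|\simeq S^{n-1}$. Let $T$ be the topological abelian group $K(\Z,n-1)$, and let $\theta:|P|\to T$ represent a generator. The powers $H^\sigma$, with their projections, form a presheaf $H^\bullet$ of pointed spaces on $P$. Put
\[
F(\sigma)=T_+\wedge H^\sigma .
\]
The constant group $T$ acts on $F$, so its global element $\theta$ gives an automorphism $\alpha$ of $F$.

Let $\CC_0$ be obtained from $P$ by adding an object $\infty$ with $\Map(\sigma,\infty)=F(\sigma)$, and with no non-identity arrows out of it. An object of $\Fun(\CC_0,\Sp)$ is a triple $(X,Y,\phi)$, with $X:P\to\Sp$ and $\phi:F\otimes_PX\to Y$. The automorphism $\alpha$ acts on $\CC_0$, and acts on triples by precomposing $\phi$ with $\alpha\otimes X$. Finally put
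\[
B=H^{[n]},\qquad\EE=\Fun(B\times\CC_0,\Sp),
\]
with $\alpha$ acting trivially on $B$.

\para{Supports} For $X:P\to\Sp$ let $Z=\colim X$, with its projection $q:Z\to|P|$. Let $W_z$ be the fibre of $H^\bullet\otimes_PX\to Z$ at $z$. Then the fibre of $F\otimes_PX\to Z$ is $T_+\wedge W_z$, and $\alpha\otimes X$ acts on it through the element $\theta q(z)$ of $T$. Let $I(z)$ be the intersection of all $\sigma$ such that $X(\sigma)$ meets the component of $z$. A map $X\to X'$ can only shrink $I(z)$.

\begin{lemma}\label{collapse}
If $I(z)$ is empty then $W_z$ is contractible.
\end{lemma}

\begin{proof}
Over the component of $z$, the coend is $W=\colim_{j\in J}H^{\sigma(j)}$, where $J$ is a component of the opposite of the category of elements of $X$. The projections give a map $|J|\times H^{[n]}\to W$. Each factor of $H^{[n]}$ is collapsed over some $j$, hence is null in $W$ over every $j$. So all the maps $H^{\sigma(j)}\to W$ are trivial on $\pi_1$.

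For an acyclic space $A$, the map $W\to\Map(A,W)$ is the inclusion of the components which are trivial on $\pi_1$; this is the universal property of the plus construction~\cite{HH}. Hence the identity of $W$, as a point of $\lim_j\Map(H^{\sigma(j)},W)$, comes from $\Map(|J|,W)$. So the projection $W\to|J|$ has a left inverse. The base points give it a right inverse.
\end{proof}

\begin{prop}\label{trivial}
The automorphism $\alpha$ of $\EE$ is $(n-2)$-trivial.
\end{prop}

\begin{proof}
A diagram $J\to\EE$ with $\dim J\le n-2$ has a first component $X:J\times B\to\Fun(P,\Sp)$. It suffices to show that $\alpha\otimes X$ is homotopic to the identity, naturally over $J\times B$. Let $\ZZ\to J\times B$ be the left fibration classified by $Z=\colim X$. We must trivialise the action of $\theta q$ on the functor $z\mapsto T_+\wedge W_z$ on $\ZZ$.

The vertices with $I(z)\ne\emptyset$ span a sieve $\ZZ_+$. By Lemma~\ref{collapse} the functor has contractible values outside $\ZZ_+$, so it is right Kan extended from $\ZZ_+$. It is therefore enough to show that $\theta q$ is null on $|\ZZ_+|$.

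First, $q$ is homotopic there to the map $I:\ZZ_+\to P\op$. Indeed, the category of elements of $X$, over $J\times B\times P$, maps to $\ZZ$ by what is up to equivalence a cocartesian fibration with weakly contractible fibres. So we may check the claim on the preimage of $\ZZ_+$. There the inclusion $I(z)\subseteq\sigma$ defines a map to the poset of intervals of $P$, and the two projections from that poset to $|P|$ are homotopic.

Second, in the spine of a simplex of $\ZZ$, at most $n-2$ edges are non-degenerate in $J$, and $I$ is constant along the others. So $I$ lands in the $(n-2)$-skeleton of the nerve of $P\op$, on which $\theta$ is null.
\end{proof}

The element $0\in T$ gives a section $H^\bullet\to F$ of the projection. Composing it with $p:B\to\lim H^\bullet$ gives a map $s:B\to\lim F$.

\begin{prop}\label{moved}
The maps $s$ and $\alpha s$ are not homotopic.
\end{prop}

\begin{proof}
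Suppose they are. Every self-homotopy of $p$ lifts to one of $s$ through the section, so we may assume the homotopy lies over $p$. Let $S(\sigma,b)$ be the fibre of the universal cover of $H^\sigma$ over the image of $b\in B$. The corresponding fibre of $F(\sigma)\to H^\sigma$ is $T*S(\sigma,b)$. So the sections $0$ and $\theta$ of $T$ become homotopic in the diagram $T*S$ on $P\op\times B$.

Take rational chains. Then
\[
C_*(T*S)/C_*(S)\simeq C_*(T)\otimes L,\qquad L=\operatorname{cofibre}(\Q[S]\to\Q).
\]
Evaluating the fundamental class of $T$, we find that $\theta\in H^{n-1}(P\op\times B;\Q)$ vanishes with coefficients in $L$. Hence it lifts to coefficients in $\Q[S]$. Put $V(\sigma)=C^*(B;\Q[S(\sigma,-)])$. Augmentation and restriction to a point of $B$ give a map from $V$ to the constant diagram $\Q$, and we have shown that this map is non-zero.

On the other hand, $H$ is finite and has no non-zero $H^0$ with coefficients in $\Q[\pi_1H]$. By the K\"unneth formula, $V(\sigma)$ has cohomology only in degrees $\ge|\sigma|$. Filter $V$ by diagrams concentrated at a single $\sigma$. The colimit over $P\op$ of such a piece is $V(\sigma)\otimes C_*(\Delta^\sigma,\partial\Delta^\sigma)$, which lowers cohomological degree by $|\sigma|-1$. So $\colim V$ has cohomology only in degrees $\ge1$, and every map $\colim V\to\Q$ is zero. This is a contradiction.
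\end{proof}

\begin{proof}[Proof of Theorem C]
Identify $P^\triangleright$ with the poset of non-empty subsets of $[n]$. The functors $P^\triangleright\to\CC_0$ which are the identity on objects form a union of components of the space of all functors, equivalent to $\lim F$. So $s$, followed by the Yoneda embedding, gives a diagram $D$ in $\EE$, which we complete by $D_\emptyset=1$. By the Yoneda lemma, an equivalence $\alpha D\simeq D$ would give $\alpha s\simeq s$, contradicting Proposition~\ref{moved}. The colimit of $D_\sigma$ is $B$ or $B\times|\CC_0|$, hence connected. Proposition~\ref{trivial} gives the rest.
\end{proof}

\section{Equivalent models of type theory (Theorem D)}\label{sec:models}

In an ultraproduct, a sequence of $k$-trivial automorphisms becomes trivial. To exploit this we need to know that the meaning of a closed type depends only on the underlying $\infty$-category of a model and its universes.

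\para{Simplicial models} A \emph{model} is a category with families equipped with the operations of the type theory. This notion is algebraic, and the syntax is the initial model. A small model is \emph{simplicial} if its contexts are enriched in Kan complexes, in such a way that
\begin{enumerate}
\item[(i)] each $\Map(\Delta,-)$ sends display maps to fibrations, and preserves their pullbacks and the terminal object;
\item[(ii)] the reflexivity maps are homotopy equivalences;
\item[(iii)] the adjunction defining $\Pi$ is simplicial.
\end{enumerate}
Simplicial models are closed under ultraproducts. Both the underlying quasi-category and the interpretation of closed types commute with ultraproducts.

\para{Injective presheaves}\label{standard} Let $\NN$ be the category of simplicial presheaves on a small simplicial category, with the injective model structure. We use the following facts. For every sufficiently large inaccessible $\kappa$ there is a univalent fibration with fibrant base, of which every $\kappa$-small fibration is a strict pullback, and classifying maps can be extended along monomorphisms~\cite{Sh-univ}. It presents the classifier of relatively $\kappa$-compact maps~\cite[Cor.~4.1]{Stenzel}. Apart from membership in the universes, $\NN$ has all our inductive types~\cite{LS}.

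A sequence $\kappa_0<\kappa_1<\cdots$ thus gives universes $V_i$, which we can arrange to be nested, and a model of the core. As contexts we take the fibrant objects below a further inaccessible. Once the inductive types are added in \ref{inductive}, this simplicial model is what we call a standard interpretation.

Here and below, each operation is specified in its generic context, one universe level at a time. Every choice is a classifying map or a solution of a lifting problem. It is always taken to extend the choice at the previous level, along the monomorphism of generic contexts. This ensures stability under substitution, and cumulativity.

\para{The model of correspondences}\label{corr} Let $\MM$ and $\MM'$ be simplicial models. Let $\varphi$ be an equivalence of their underlying $\infty$-categories which preserves the universal family over each $U_i$, up to equivalence. Represent $\varphi$ by Dwyer--Kan equivalences $\MM\leftarrow\DD\to\MM'$, and let $\NN$ be the category of simplicial presheaves on $\DD$, with universes larger than all three categories.

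Mapping out of a projectively cofibrant resolution of the hom bimodule of $\DD$ is an endofunctor of $\NN$. It preserves limits, turns pointwise fibrations into injective ones, and does not change the homotopy type of a pointwise fibrant object. Composing it with the restricted Yoneda embeddings gives functors $f:\MM\to\NN$ and $f':\MM'\to\NN$. They send display maps to fibrations, and preserve their pullbacks and the terminal object. They present the $\infty$-categorical Yoneda embedding, with $f\simeq f'\varphi$. So they preserve $\Pi$ and identity types up to equivalence, hence also contractibility and univalence.

We build a model of the core over $\MM\times\MM'$. Everything in it has a \emph{base part} in $\MM\times\MM'$ and an \emph{upper part} in $\NN$. A context is a pair $(\Delta,\Delta')$ with a map $\Delta_1\to f\Delta\times f'\Delta'$. A type of level $i$ is a pair $(A,A')$ with a family
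\[
A_1:fA\times f'A'\to V_i\quad\text{over }\Delta_1
\]
which is \emph{bijective}, meaning that its total space $\bar A$ maps by equivalences to $fA$ and to $f'A'$. A term is a pair $(a,a')$ with a section of $A_1(fa,f'a')$. Context extension is given by $\bar A$. The upper parts of the type formers are as follows.

For $1$ and $\Sigma$ take the unit and the sum of the upper parts. For $\Pi$, at a pair $(g,g')$, take
\[
\prod_{x,x'}\ \prod_{r:A_1(x,x')}B_1(r)(gx,g'x').
\]
These satisfy the strict rules because the operations of $\NN$ do. They are bijective, in the last case by function extensionality in $\NN$.

For identity types, consider the reflexivity map from $\bar A$ to the object consisting of two points of $\bar A$ and identifications of their images in $f\mathrm{Id}_A$ and $f'\mathrm{Id}_{A'}$. Factor it through its mapping path space over $\Delta_1$. The second factor is the upper part, and is bijective by two-out-of-three. The first factor is an acyclic cofibration, stably under base change, and lifting against it gives the eliminator with its computation rule.

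For $U_i$, at a pair $(a,a')$, take the object of bijective $V_i$-valued families on $f\mathrm{El}(a)\times f'\mathrm{El}'(a')$. We form it as a strict subobject of the object of all families, namely the image of the proposition expressing bijectivity. This image is a retract of that proposition, hence a fibration. Its terms are exactly the types of level $i$. By univalence of $V_i$ it is equivalent to the type of equivalences $f\mathrm{El}(a)\simeq f'\mathrm{El}'(a')$. The families $f\mathrm{El}$ and $f'\mathrm{El}'$ are univalent and, by the hypothesis on $\varphi$, equivalent. So this upper part is bijective.

Finally, note the following \emph{lifting principle}. If both base parts of a type are contractible, then bijectivity makes its upper part an acyclic fibration, so every pair of base terms lifts. This provides function extensionality and univalence.

\begin{lemma}\label{inductive}
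The core models of \ref{standard} and \ref{corr} have the inductive types. In the second case these lie strictly over those of $\MM$ and $\MM'$.
\end{lemma}

\begin{proof}
We treat both cases together, regarding the first as having trivial base part.

Suppose at first that the computation rules are only required up to identification. Then the small types with constructors which satisfy induction form a proposition, and for each of them the type of eliminators into a given motive, with their computation rules, is contractible~\cite{AGS,Sojakova}. In the first case this proposition holds, since the inductive types of $\NN$ have small homotopy fibres when their parameters are small. In the second case the lifting principle supplies an upper part for the type with its constructors and, for any such upper part, for the eliminators. In either case the admissible choices form acyclic fibrations over the generic contexts.

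We now make the rules for point constructors strict. Let $X$ be the upper part of the type, viewed over the object $S$ of parameters and base elements. The upper parts of the point constructors make $X$ an algebra $c:\PP X\to X$ for a polynomial endofunctor $\PP$ of $\NN/S$. Let $(-)^+$ be the partial map classifier of the topos $\NN/X$, and let $X^\flat$ be the initial algebra of $Y\mapsto(\PP Y)^+$ on that topos. It is an indexed $W$-type, so it has small fibres and is stable under change of parameters. It is injective in $\NN/X$, so $X^\flat\to X$ is an acyclic fibration. The inclusion $\PP X^\flat\subseteq(\PP X^\flat)^+$ makes this a map of $\PP$-algebras. We replace $X$ by $X^\flat$, lifting the path constructor along the induced acyclic fibration of path spaces.

Every algebra map $Y\to X^\flat$ which is an acyclic fibration has a section which is an algebra map. Indeed $X^\flat$ is the union of a transfinite chain with $X_0=\emptyset$ and $X_{\beta+1}=(\PP X_\beta)^+$. Given the section $e$ on $X_\beta$, define it on $\PP X_\beta$ as $c\circ\PP e$. By induction the two agree on the intersection $\bigcup_{\gamma<\beta}\PP X_\gamma$. Then extend to $X_{\beta+1}$ by lifting.

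The base eliminators compute strictly. So the upper part of a motive, evaluated at them, is a fibration of algebras $Y\to X^\flat$. The first step gave a section $e$ and a fibrewise homotopy $h:ec\simeq c\,\PP e$. Let $Y'\to X^\flat$ be the acyclic fibration of fibrewise paths starting at $e$. Concatenation with $h$ makes $Y'$ an algebra over $Y$. An algebra section of $Y'$ gives a section $e'$ with $e'c=c\,\PP e'$, together with a path from $(e,h)$ to $e'$ with its constant homotopy. We take $e'$ as the eliminator, and transport the rule for the path constructor along this path.
\end{proof}

\begin{prop}\label{invariance}
In the situation of \ref{corr}, we have $\varphi\den A_{\MM}\simeq\den A_{\MM'}$ for every closed type $A$.
\end{prop}

\begin{proof}
By initiality, the interpretation of $A$ in the model of correspondences lies over its interpretations in $\MM$ and $\MM'$. Its upper part gives $f\den A_{\MM}\simeq f'\den A_{\MM'}$. Now use $f\simeq f'\varphi$ and the Yoneda lemma.
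\end{proof}

\begin{proof}[Proof of Theorem D]
Otherwise there are, for every $k$, a $k$-trivial automorphism $\alpha_k$ of some $\EE_k$ and a standard interpretation $\MM'_k$ in $\EE_k^{\alpha_k}$, for which the monodromy of $\den A$ moves a point $a_k$. Take a standard interpretation in $\EE_k$ with the same cardinals, and let $\MM_k$ be its slice over the constant circle. This presents $\EE_k^{\id}$, and in it $\den A$ has the form $(x_k,\id)$. Throughout we restrict to objects below the cardinal which bounds the contexts.

Form the ultraproducts $\EE$, $\alpha$, $\MM$, $\MM'$ over a non-principal ultrafilter. The equivalences $\alpha_k\simeq\id$ on $k$-skeleta combine to a natural equivalence $\nu:\alpha\simeq\id$, because any simplex lies in the $k$-skeleton for almost all $k$. Ultraproducts commute with finite limits, so $\MM$ and $\MM'$ present $\EE^{\id}$ and $\EE^\alpha$. These are equivalent by
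\[
\varphi(x,\xi)=(x,\xi\circ\nu_x).
\]

On either side, the universal family over $U_i$ is terminal in the category of cartesian squares between those maps whose underlying map in $\EE_k$ is $\kappa_i$-small for almost all $k$. Since $\varphi$ does not change underlying maps, it preserves these families. By Proposition~\ref{invariance}, $\den A_{\MM'}\simeq(x,\nu_x)$. Naturality of $\nu$ shows that this object has trivial monodromy. But its monodromy moves the ultraproduct of the $a_k$.
\end{proof}

\section{The dichotomy (Theorem E)}\label{sec:dich}

For the negative half we must store the cubes of Theorem~C, for all $n$ at once, in the algebras of a single theory.

\para{A monoid of idempotents} Let $I$ be the monoid of finite sets of dyadic rationals in $(0,1)$, under union. Thompson's group $\mathsf F$ acts on these rationals. It is finitely presented, it is transitive on points and on unordered pairs, and its point stabilisers are finitely generated~\cite{CFP}. It follows, as for the wreath products of \cite{Cornulier}, that $M=I\rtimes\mathsf F$ is a finitely presented monoid. One adds to $\mathsf F$ an idempotent which commutes with the generators of a stabiliser and with one other conjugate of itself.

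Let $\TT'$ be the theory of $\TT$-algebras with an action of $M$ by endomorphisms, and with one further unary operation $r$, subject to no axiom.

\begin{lemma}\label{reflect}
If $\TT$ has no Taylor term, there is a functor $L$ from pointed $I$-spaces to $\TT'$-algebras with the following property. For presheaves $X$ and $X'$ of pointed $I$-spaces, $LX\simeq LX'$ implies that $X\simeq X'$ as $I$-objects.
\end{lemma}

\begin{proof}
A pointed set $Y$ is naturally a retract of the free $\TT$-algebra on $Y$: evaluate the idempotent terms by the morphism of \ref{taylor}, and send all other terms to the base point. A pointed $I$-set $X$ is naturally an $I$-equivariant retract of $M_+\wedge_IX=\bigvee_{g\in\mathsf F}gX$. Let $LX$ be the free $\TT$-algebra on the latter set. We obtain natural $I$-maps $\iota:X\to LX$ and $\rho:LX\to X$ with $\rho\iota=\id$, and we let $r$ act as $\iota\rho$. Extend all of this by sifted colimits from finitely generated free pointed $I$-sets to pointed $I$-spaces.

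If $\phi:LX\to LX'$ is an equivalence, then $\rho\phi\iota$ is an $I$-map. Since $\phi$ commutes with $r$ up to homotopy, $\rho\phi^{-1}\iota$ is inverse to it on underlying objects.
\end{proof}

\begin{proof}[Proof of Theorem E]
(i) An extension of $\TT$ again has a Taylor term, so it suffices to treat $\TT$. By Lemma~\ref{simple} and Theorem~A, every $\TT$-algebra in a presheaf topos is a diagram of complete objects. Apply Theorem~B to the Lawvere category of $\TT$. By Remark~\ref{maps} we can impose the condition that the projections induce equivalences $X(m)\to X(1)^m$.

(ii) Suppose a closed type $A$ defines $\TT'$. Take $k$ as in Theorem~D, and $(\EE,\alpha,D)$ as in Theorem~C with $n=k+2$. Write $\den A=(x,\xi)$ in $\EE^\alpha$. The forgetful functor $\EE^\alpha\to\EE$ is the passage to a slice, so $x$ classifies the small $\TT'$-algebras in $\EE$. The universal algebra lives in $\EE^\alpha$, so the monodromy sends the class of an algebra $Y$ to the class of $\alpha Y$. By Theorem~D, therefore, $\alpha Y\simeq Y$ for every small algebra $Y$.

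Identify $[n]$ with a set of dyadic rationals, and let $S\in I$ act on its subsets by $\sigma\mapsto\sigma\setminus S$. The category of elements of this $I$-set maps to the poset indexing $D$, and this functor has the section $(\sigma\supseteq\tau)\mapsto\sigma\setminus\tau$. So $X=\coprod_\sigma D_\sigma$ is an $I$-object, pointed by $D_\emptyset$. Taking $Y=LX$ and applying Lemma~\ref{reflect}, we get $\alpha X\simeq X$.

On the components of the colimit this equivalence induces an automorphism of the $I$-set of subsets of $[n]$. That automorphism is the identity, since a subset is determined by its stabiliser. So the equivalence is one of diagrams on the category of elements, and restricting along the section gives $\alpha D\simeq D$. This contradicts Theorem~C.
\end{proof}

\para{Remark} Some hypothesis on the objects is needed in Theorem~B, already for the semi-simplicial shape. The semi-simplicial object with $j$-simplices $\coprod_{|\sigma|=j+1}D_\sigma$ is moved by $\alpha$, because the semi-simplicial $n$-simplex has no non-trivial automorphism. By Theorem~D, no closed type classifies arbitrary semi-simplicial objects.

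\end{document}
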